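\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{subsection}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}
\title[Secondary classes and finite monodromy]{Secondary Classes of Flat Bundles Come from Finite Monodromy}
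\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Cheeger and Simons \cite{CS} attach to a complex local system $V$ on a manifold $X$ classes
$$
\hat c_n(V)\in H^{2n-1}(X,\C/\Z(n)).
$$
On a smooth variety these have algebraic counterparts. Esnault \cite{E2} constructs algebraic differential characters $c_n(E,\nabla)$, which refine the Chern classes in the Chow groups. At the generic point they give the algebraic Chern-Simons classes $w_n(E,\nabla)$ of Bloch and Esnault \cite{BE}. For flat connections and $n\ge 2$, the theory raises two questions. Do the classes vanish at the generic point (\cite{BE}, 0.3.1)? What is their coniveau (\cite{E3}, 2.3)?

Both questions can be put for $\hat c_n(V)$ itself. When the monodromy is finite, Esnault \cite{E1} showed that $\hat c_n(V)$ has coniveau $n-1$, which is the largest possible for a nonzero class of degree $2n-1$. For general $V$, Reznikov \cite{R} proved that $\hat c_n(V)$ is torsion, and Iyer and Simpson \cite{IS} recently extended this to canonical extensions across a normal crossing divisor. These theorems do not identify the torsion class, and a torsion class need not vanish at the generic point.

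We show here that the general case reduces to the finite one. Our main result (Theorem \ref{thm:finite}) is the following.

\smallskip
\noindent{\it For every complex local system $V$ on a smooth quasi-projective complex variety $X$, there is a local system $W$ on $X$ with finite monodromy such that
$$
\hat c_n(V)=\hat c_n(W)\quad\text{in } H^{2n-1}(X,\C/\Z(n))\quad\text{for all } n\ge 2 .
$$}

\noindent The system $W$ is built from the Brauer lifts of two modular reductions of a deformation of $V$. The theorem and its proof have the following consequences for $n\ge2$.
\begin{enumerate}
\item[1)] The class $\hat c_n(V)$ lifts to the higher Chow group $CH^n(X,1;\Q/\Z)$. So it vanishes outside a closed subset of codimension $n-1$, and Zariski locally on $X$ (\ref{thm:coniveau}). This settles both questions for the Cheeger-Simons classes.
\item[2)] For every flat algebraic connection, whatever its singularities at infinity, $w_n(E,\nabla)$ is an {\it integral} unramified class (\ref{thm:integral}). In \cite{BE} it is shown to be rational for projective $X$.
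\item[3)] If $X$ is projective, the $n$-th Chern class of a flat bundle in integral Deligne cohomology is the class of a {\it torsion algebraic cycle}. The same holds for the canonical extension of a local system with unipotent local monodromy, for instance for the Gau\ss-Manin bundles of a semistable family in any weight (\ref{thm:cycles}). This strengthens the torsion statements for Deligne classes in \cite{R} and \cite{IS}.
\end{enumerate}
Statement 1) is particular to Chern classes. It fails for the basic secondary class of the group $G_2$ (\ref{ex:G2}).

We do not prove that $w_n(E,\nabla)=0$ in characteristic $0$. That question, and the related vanishing in the rational Griffiths group (see \cite{BE}, \cite{L}), remain open. What 2) gives is the vanishing of $w_n$ modulo integral classes. In characteristic $p>2n-1$ we do prove $w_n=0$ for all flat connections (\ref{thm:charp}). This was shown in \cite{BE} for Gau\ss-Manin systems.

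The proof of the main result has two steps. A local system over a ring $R$ defines a map from $X$ to $BGL(R)^+$. After a deformation we may take for $R$ a henselian ring of algebraic numbers, and the map then has finite order. In the second step, the rigidity of $K$-theory shows that such a map is determined by its reduction to the residue field, away from the residue characteristic. Two primes then determine it completely.

\subsection{Sources of the ideas}
The first step follows the strategy of Reznikov \cite{R}, with hermitian forms used as in \cite{R} and \cite{IS}. Iyer and Simpson construct a map to $BGL^+$ for canonical extensions by patching filtrations. We obtain such a map by d\'evissage, because we need it over rings of mixed characteristic. The use of Brauer lifts in $K$-theory is due to Quillen \cite{Q1}. Playing two primes against each other is the device by which Deligne and Sullivan \cite{DS} trivialize the topological bundle underlying a local system on a finite cover.

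\section{Notations} \label{sec:not}

\begin{enumerate}
\item[1)] Except in section \ref{sec:p}, $X$ is a connected smooth quasi-projective variety over $\C$, $D\subset X$ is a simple normal crossing divisor, and $U=X-D$. {\it We assume that $D$ is empty or that $X$ is projective.} Local systems and cohomology refer to the classical topology, in which $X$ has the homotopy type of a finite complex.

\item[2)] $R$ is a field or a Dedekind domain. An {\it $R$-local system on $(X,D)$} is a local system of free $R$-modules of finite rank on $U$, with unipotent monodromy around each component of $D$. For $R=\C$, $E(V)$ is Deligne's canonical extension of $V\otimes\sO_U$, a holomorphic bundle on $X$ \cite{D}. Its formation is local, exact, and compatible with pull-back. It is algebraic if $X$ is projective.

\item[3)] $\sR\subset\Hom(\pi_1(U),GL_r)$ is the closed $\Q$-subscheme of representations which are unipotent around $D$. Two $\C$-local systems on $(X,D)$ are {\it deformations} of each other if they lie in the same connected component of $\sR(\C)$.

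\item[4)] $K(R)$ is the connective $K$-theory spectrum, and
$$
\tilde K(X;R)=[X,BGL(R)^+]\subset K(R)^0(X).
$$
A rational spectrum is a product of Eilenberg-MacLane spectra, so
$$
\tilde K(X;R)\otimes\Q=\bigoplus_{i\ge1}H^i(X,K_i(R)\otimes\Q).
$$
We write $x_i$ for the components of a class $x$. The first one is given by the determinant.

\item[5)] We use the following properties of the classes $\hat c_n$ (\cite{CS}, and \cite{DHZ} for e)). Signs marked $\pm$ depend on conventions and play no role.
\begin{enumerate}
\item[a)] The Bockstein $\beta\hat c_n\in H^{2n}(\Z(n))$ is $\pm$ the topological Chern class.
\item[b)] For a trivial bundle with connection matrix $A$, where $dA+A^2=0$, $\hat c_n$ is the class modulo $\Z(n)$ of the closed form
$$
TP_n(A)=\pm\frac{(n-1)!^2}{(2n-1)!}\Tr A^{2n-1}.
$$
\item[c)] One has $\hat c_n(V^\vee)=(-1)^n\hat c_n(V)$ and $\hat c_n(\bar V)=\overline{\hat c_n(V)}$. For $n\ge2$, $\hat c_n$ is constant along smooth paths of local systems.
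\item[d)] $\hat c_n(V\oplus V')=\hat c_n(V)+\hat c_n(V')+\sum_{0<i<n}\pm\hat c_i(V)\cup\beta\hat c_{n-i}(V')$.
\item[e)] The image $v_n$ of $\hat c_n$ in cohomology with coefficients in $\C/\R(n)$ is a nonzero multiple of Borel's primitive class.
\end{enumerate}
Since $\C/\Z(n)$ is divisible, a cohomology class with these coefficients is the same as a homomorphism on integral homology. Hence $\hat c_n$ defines a class on the classifying space of the discrete group $GL(\C)$, and so on $BGL(\C)^+$. The identities above hold for these universal classes.

\item[6)] $M^n(X)$ is the image of the cycle map
$$
CH^n(X,1;\Q/\Z)\to H^{2n-1}(X,\Q(n)/\Z(n))\to H^{2n-1}(X,\C/\Z(n))
$$
on Bloch's higher Chow group \cite{Bl}. The cycle map commutes with pull-back, finite push-forward and Bockstein maps.

\item[7)] $N^aH^i$ is the subgroup of classes which vanish outside a Zariski closed subset of codimension $\ge a$. $\sH^i(\Lambda)$ is the Zariski sheaf associated to $H^i(-,\Lambda)$. $c_n^{\sD}$ is the Chern class in the Deligne cohomology group $H^{2n}_{\sD}(X,\Z(n))$.
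\end{enumerate}

\section{The $K$-theory class of a local system}

\subsection{Construction}

Let $\Omega\subset X$ be open in the classical topology. Let $\sP_R(\Omega)$ be the exact category of local systems of finitely generated projective $R$-modules on $\Omega-D$ which are unipotent around $D\cap\Omega$. Then
$$
\bK_R:\Omega\mapsto K(\sP_R(\Omega))
$$
is a presheaf of spectra on $X$. Constant local systems give a map to $\bK_R$ from the constant presheaf $K(R)$.

\begin{lem} \label{lem:stalk}
The map $K(R)\to\bK_R$ is an equivalence on every stalk.
\end{lem}

\begin{proof}
Suppose that $s\ge 0$ components of $D$ pass through the given point, and let $\Omega$ be a small coordinate polydisc around it. Write the $s$ commuting monodromy operators as $1+N_j$. Let $\sM$ be the abelian category of finitely generated $R[N_1,\ldots,N_s]$-modules killed by a power of $I=(N_1,\ldots,N_s)$. Then $\sP_R(\Omega)$ is the full subcategory of $\sM$ consisting of the modules which are projective over $R$.

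This subcategory is closed under extensions and subobjects. Every object of $\sM$ is a quotient of a sum of modules $R[N_1,\ldots,N_s]/I^m$, which belong to it. So $K(\sP_R(\Omega))\simeq K(\sM)$ by the resolution theorem. Every object of $\sM$ has a finite filtration with quotients killed by $I$. So $K(R)\to K(\sM)$ is an equivalence by d\'evissage and the regularity of $R$ (\cite{Q2}, \S\S\ 4, 5).
\end{proof}

A stalkwise equivalence induces an isomorphism on hypercohomology, and the hypercohomology of a constant presheaf on a manifold is the corresponding generalized cohomology (see \cite{J}). Thus
$$
{\mathbb H}^0(X,\bK_R)=K(R)^0(X).
$$

\begin{defn}
An $R$-local system $V$ of rank $r$ on $(X,D)$ has a class $[V]$ in $\pi_0\bK_R(X)$. We denote by $\cl V\in\tilde K(X;R)$ the image of $[V]-r$ in ${\mathbb H}^0(X,\bK_R)$.
\end{defn}

\begin{prop} \label{prop:formal}
\begin{enumerate}
\item[1)] The class $\cl V$ is additive on short exact sequences.
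\item[2)] It is compatible with extension of scalars $R\to R'$, with duality, and with pull-back by morphisms $f:(Y,D')\to(X,D)$ such that $f^{-1}(D)\subset D'$.
\item[3)] If $V$ extends to a local system on $X$, then $\cl V$ is the class of the map $X\to BGL_r(R)\to BGL(R)^+$. If moreover the monodromy is finite, then $\cl V$ is torsion.
\end{enumerate}
\end{prop}

\begin{proof}
1) holds already in $\pi_0\bK_R(X)$. The operations in 2) are exact functors which commute with restriction and preserve constant local systems.

For 3), apply 2) to $(X,D)\to(X,\emptyset)$ to reduce to $D=\emptyset$. The class of an object is defined by the natural map from the groupoid of objects of an exact category to its $K$-theory space. The groupoids of local systems of rank $r$ form the stack associated to the constant groupoid $BGL_r(R)$, which gives the first assertion. If the monodromy group $G$ is finite, the map factors through $BG$. As $BG$ has the rational homology of a point, all components $\cl V_i$ vanish.
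\end{proof}

\subsection{Secondary classes}

\begin{defn}
For a $\C$-local system $V$ on $(X,D)$, we set
$$
\hat c_n(V)=\cl V^*\hat c_n\in H^{2n-1}(X,\C/\Z(n)).
$$
\end{defn}

By \ref{prop:formal}, this is the class of Cheeger and Simons when $D$ is empty. In general it extends their class from $U$ to $X$. We shall not need to compare it with the extension defined in \cite{IS}.

\begin{prop} \label{prop:deligne}
There are classes $b_n\in H^{2n-1}(BGL(\C)^+,\C/\Z(n))$ with the following property. If $X$ is projective and $V$ is a $\C$-local system on $(X,D)$, then $c_n^{\sD}(E(V))$ is the image of $\cl V^*b_n$. In particular it depends only on $\cl V$.
\end{prop}

\begin{proof}
For a complex manifold $S$, let $\bK^{\rm an}_S$ be the presheaf of $K$-theory spectra of holomorphic vector bundles. The construction of Chern classes by Gillet \cite{Gi} and Beilinson \cite{Be} gives morphisms
\begin{equation} \label{eq:gillet}
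\Omega^\infty\bK^{\rm an}_S\to K(\Z(n)_{\sD},2n)
\end{equation}
in the local homotopy category. They are natural in $S$ and send a bundle to its $n$-th Chern class. When $S$ is a point, one has $\Z(n)_{\sD}=\C/\Z(n)[-1]$, and \eqref{eq:gillet} is a class $b_n$ as in the statement.

The exact functor $V\mapsto E(V)$ induces a map $\bK_\C\to\bK^{\rm an}_X$. Its restriction to the constant presheaf $K(\C)$ is the pull-back of bundles from a point. Compose with \eqref{eq:gillet}, and apply \ref{lem:stalk} and the naturality for the map from $X$ to a point.
\end{proof}

\begin{prop} \label{prop:rigid}
Let $V$ be a $\C$-local system on $(X,D)$.
\begin{enumerate}
\item[1)] For $n\ge2$, the class $\hat c_n(V)$ is invariant under deformation. If $X$ is projective, so is $c_n^{\sD}(E(V))$.
\item[2)] $V$ has a deformation whose determinant has finite order and which is defined over $\sO_F[1/m]$, for a number field $F\subset\C$ and an integer $m\ge1$.
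\end{enumerate}
\end{prop}

\begin{proof}
1) Two points of a connected component of $\sR(\C)$ are joined by a chain of irreducible affine curves. So it suffices to compare the fibers $V_t$ of an $R$-local system ${\mathcal V}$ on $(X,D)$, where $R$ is the coordinate ring of a smooth connected affine curve $T$. By \ref{prop:formal}, $\cl{V_t}$ is the composite of $\cl{\mathcal V}$ with the evaluation map
$$
e_t:BGL(R)^+\to BGL(\C)^+ .
$$
It is therefore enough to see that $e_t^*\hat c_n$ and $e_t^*b_n$ do not depend on $t$.

Every homology class of $BGL(R)^+$ comes from a finite complex carrying an $R$-local system. So the assertion for $\hat c_n$ follows from \ref{sec:not}, 5c). On the curve $T$ one has $\Z(n)_{\sD}\simeq\C/\Z(n)[-1]$ for $n\ge2$. Hence the composite of $K(R)\to\bK^{\rm an}_T$ with \eqref{eq:gillet} is a class in $H^{2n-1}(BGL(R)^+\times T,\C/\Z(n))$. Its restriction over $t$ is $e_t^*b_n$, and $T$ is connected.

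2) The determinant of $V$ is a character of $H_1(X,\Z)$. Write it as $\epsilon\chi^{-r}$, where $r$ is the rank, $\epsilon$ has finite order, and $\chi$ lies in the identity component of the character group. Then $V\otimes\chi$ is a deformation of $V$ with determinant $\epsilon$. The subscheme $\{\det=\epsilon\}$ of $\sR$ is defined over $\bar\Q$, so each of its connected components has a $\bar\Q$-point. As $\pi_1(U)$ is finitely generated, such a point is defined over some $\sO_F[1/m]$.
\end{proof}

\subsection{Torsion}

We use two theorems.

The first is due to Mochizuki (\cite{Mo}, Theorem 10.5). {\it Every $\C$-local system on $(X,D)$ has a deformation which underlies a polarized complex variation of Hodge structure.} When $X$ is projective and $D\neq\emptyset$, this includes the assertion that the deformation stays unipotent around $D$, for which see also \cite{IS}.

The second is due to Borel \cite{Bo}. {\it Let $L$ be algebraic over $\Q$ and let $i\ge2$. If $i$ is even, then $K_i(L)\otimes\Q=0$. If $i$ is odd, an element of $K_i(L)\otimes\Q$ is zero as soon as its Borel regulator vanishes for every embedding $L\to\C$.} This is proved for number fields and passes to their unions.

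From now on, a {\it henselian number ring} is the henselization $R$ of some $\sO_F$ at a maximal ideal. It is a discrete valuation ring, its residue field $k$ is finite, and its fraction field $L$ is algebraic over $F$.

\begin{prop} \label{prop:torsion}
Let $R$ be a henselian number ring, and let $V$ be an $R$-local system on $(X,D)$ whose determinant has finite order. Then $\cl V$ is torsion in $\tilde K(X;R)$.
\end{prop}

\begin{proof}
We first show that $v_n(V')=0$ for every $\C$-local system $V'$ on $(X,D)$ and all $n\ge2$. By \ref{prop:rigid} and Mochizuki's theorem, we may assume that $V'$ carries a nondegenerate flat hermitian form. Then $V'\cong\overline{V'}^\vee$. Complex conjugation acts on $\C/\R(n)$ by $(-1)^{n-1}$. So \ref{prop:formal}, 2) and \ref{sec:not}, 5c) give
$$
v_n(V')=v_n(\overline{V'}^\vee)=(-1)^n(-1)^{n-1}v_n(V'),
$$
and $v_n(V')=0$.

Now put $x=\cl V$. The component $x_1$ vanishes by the assumption on the determinant. For $i\ge2$ the map $K_i(R)\otimes\Q\to K_i(L)\otimes\Q$ is injective, by the localization sequence and the finiteness of $K_i(k)$ \cite{Q1}. Hence $x_i=0$ for even $i$.

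Let $i=2n-1$ and let $\sigma:L\to\C$ be an embedding. Since $v_n$ is primitive, the class $v_n(V\otimes_\sigma\C)$ is obtained from $x_i$ by applying to the coefficients a nonzero multiple of the Borel regulator attached to $\sigma$. This class vanishes for every $\sigma$. So $x_i=0$ by Borel's theorem.
\end{proof}

\section{Reduction to finite monodromy}

\subsection{One prime}

Let $R$ be a henselian number ring with residue field $k$ of characteristic $p$.

\begin{lem} \label{lem:reduction}
A torsion element of $\tilde K(X;R)$ which maps to zero in $\tilde K(X;k)$ is killed by a power of $p$.
\end{lem}

\begin{proof}
Let $\Phi$ be the homotopy fiber of $K(R)\to K(k)$. By the rigidity theorem of Suslin \cite{Su} and Gabber \cite{Ga}, the map $K_*(R;\Z/\ell)\to K_*(k;\Z/\ell)$ is an isomorphism for every prime $\ell\neq p$. So $\ell$ acts invertibly on $\Phi$, and $\Phi^0(X)$ is a $\Z_{(p)}$-module. Consider the exact sequence
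$$
K(k)^{-1}(X)\to\Phi^0(X)\to K(R)^0(X)\to K(k)^0(X).
$$
The first group has a finite filtration by subquotients of the groups $H^i(X,K_{i+1}(k))$ with $i\ge0$. These are finite, so it is finite. Therefore any preimage in $\Phi^0(X)$ of the given element is torsion. A torsion element of a $\Z_{(p)}$-module is killed by a power of $p$.
\end{proof}

\begin{thm} \label{thm:one}
Let $V$ be an $R$-local system on $(X,D)$ whose determinant has finite order. Assume that $V\otimes k$ extends to a local system on $X$, with monodromy group $G$. Assume also that $R$ contains the roots of unity of order $|G|$. Then there is an $R$-local system $W$ on $X$, given by a representation of $G$, such that
$$
p^a\,(\cl V-\cl W)=0\quad\text{in }\tilde K(X;R)
$$
for some $a\ge0$.
\end{thm}

The assumption on roots of unity can always be met by enlarging the number field. This does not change $G$.

\begin{proof}
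By Brauer's theorem, the decomposition map from the Grothendieck group of $L[G]$-modules to that of $k[G]$-modules is surjective (\cite{Se}, 16.1). It is stated there over the completion of $L$, but all representations of $G$ in characteristic $0$ are defined over $L$. Choosing stable lattices, we obtain representations $B_+$ and $B_-$ of $G$ on free $R$-modules such that $B_+\otimes k$ and $(V\otimes k)\oplus(B_-\otimes k)$ have the same composition factors. We regard $B_+$ and $B_-$ as local systems on $X$.

The element $\cl V+\cl{B_-}-\cl{B_+}$ is torsion by \ref{prop:torsion} and \ref{prop:formal}, 3). It maps to zero in $\tilde K(X;k)$ by \ref{prop:formal}, 1) and 2). By \ref{lem:reduction} it is killed by a power of $p$. Choose $N\ge1$ with $N\cl{B_-}=0$, and put $W=B_+\oplus B_-^{\oplus(N-1)}$.
\end{proof}

\begin{lem} \label{lem:whitney}
Let $V$ and $W$ be $\C$-local systems on $(X,D)$ with $p^a\cl V=p^a\cl W$. Then $\hat c_n(V)-\hat c_n(W)$ is killed by a power of $p$ for every $n$. If $X$ is projective, so is $c_n^{\sD}(E(V))-c_n^{\sD}(E(W))$.
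\end{lem}

\begin{proof}
The systems $V^{\oplus p^a}$ and $W^{\oplus p^a}$ have the same class in $\tilde K(X;\C)$, hence the same classes $\hat c_n$. By \ref{sec:not}, 5d), $\hat c_n(V^{\oplus p^a})$ is the sum of $p^a\hat c_n(V)$ and a universal combination of products of the $\hat c_i(V)$ with $i<n$ and their Bocksteins. By induction on $n$, we get $\hat c_n(V)=\hat c_n(W)$ after tensoring with $\Z[1/p]$. For Deligne classes, argue in the same way with \ref{prop:deligne} and the Whitney formula.
\end{proof}

\subsection{Two primes}

\begin{thm} \label{thm:finite}
Let $V$ be a complex local system on a smooth quasi-projective complex variety $X$. There is a local system $W$ on $X$ with finite monodromy such that
$$
\hat c_n(V)=\hat c_n(W)\quad\text{for all } n\ge2 .
$$
If $X$ is projective, one has moreover $c_n^{\sD}(E(V))=c_n^{\sD}(E(W))$ for all $n\ge2$. In particular, these classes vanish on a finite \'etale cover of $X$.
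\end{thm}

\begin{proof}
By \ref{prop:rigid} we may assume that $V$ is defined over $\sO_F[1/m]$ and that its determinant has finite order. Choose distinct primes $p$ and $q$ not dividing $m$, and a maximal ideal of $\sO_F$ over each of them. After enlarging $F$, Theorem \ref{thm:one} applies over both henselizations. Embed these in $\C$ over $F$. We obtain complex local systems $W_p$ and $W_q$ with finite monodromy, such that
$$
p^a\cl V=p^a\cl{W_p},\qquad q^b\cl V=q^b\cl{W_q}\qquad\text{in }\tilde K(X;\C).
$$
Choose integers $u$ and $v$ with $up^a+vq^b=1$. Then
$$
\cl V=up^a\cl{W_p}+vq^b\cl{W_q}.
$$
Both $\cl{W_p}$ and $\cl{W_q}$ have finite order, so we may replace the two coefficients by positive integers $s$ and $t$. Then $W=W_p^{\oplus s}\oplus W_q^{\oplus t}$ satisfies $\cl V=\cl W$. The assertions follow from the definition of $\hat c_n$ and from \ref{prop:deligne}.
\end{proof}

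The same argument gives the analogue for secondary classes of the theorem of Deligne and Sullivan.

\begin{cor}
Let $V$ be an $\sO_F[1/m]$-local system on $(X,D)$ whose determinant has finite order. Assume that its monodromy is trivial modulo two maximal ideals of different residue characteristics. Then $\hat c_n(V\otimes\C)=0$ for all $n\ge1$. If $X$ is projective, all Chern classes of $E(V\otimes\C)$ of positive degree vanish in integral Deligne cohomology.
\end{cor}

\begin{proof}
Theorem \ref{thm:one} applies at both ideals with $G=1$. So $\cl{V\otimes\C}$ is killed by two coprime integers.
\end{proof}

\section{Coniveau}

\subsection{Lifting to higher Chow groups}

The case of finite monodromy is essentially the theorem of \cite{E1}. We prove it in the form we need, using Totaro's approximations of classifying spaces \cite{T}.

\begin{prop} \label{prop:finite}
If $W$ is a local system on $X$ with finite monodromy, then $\hat c_n(W)\in M^n(X)$ for all $n\ge1$.
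\end{prop}

\begin{proof}
Let $G$ be the monodromy group and $\tilde X\to X$ the corresponding \'etale $G$-cover. Choose a representation of $G$, and in it an invariant open subset $S$ on which $G$ acts freely and whose complement has codimension $>2n$. Put $B=S/G$, and let $W_B$ be the local system on $B$ given by the same representation of $G$ as $W$.

One has $CH^n(S)=0$, so $CH^n(B)$ is killed by $|G|$. Hence the $n$-th Chern class of the algebraic bundle attached to $W_B$ is the Bockstein of an element $\gamma\in CH^n(B,1;\Q/\Z)$. One also has $H^{2n-1}(B,\C)=0$, so the Bockstein
$$
\beta:H^{2n-1}(B,\C/\Z(n))\to H^{2n}(B,\Z(n))
$$
is injective. By \ref{sec:not}, 5a), the cycle class of $\pm\gamma$ is therefore $\hat c_n(W_B)$.

Let $X'=(\tilde X\times S)/G$, with its maps $\pi:X'\to X$ and $g:X'\to B$. Then $\pi^*W\cong g^*W_B$, so $\pi^*\hat c_n(W)\in M^n(X')$. The variety $X'$ is open in a vector bundle over $X$, with complement of codimension $>2n$. By homotopy invariance and localization, $\pi^*$ is bijective on $CH^n(-,1;\Q/\Z)$ and on $H^{2n-1}(-,\C/\Z(n))$. This gives the result.
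\end{proof}

To treat a nonempty divisor, we need the following.

\begin{lem} \label{lem:cover}
Let $X$ be projective and let $V$ be a $\C$-local system on $(X,D)$. For all but finitely many primes $p$, there are
\begin{enumerate}
\item[i)] a finite surjective morphism $f:Y\to X$, with $Y$ smooth and projective,
\item[ii)] a local system $W$ on $Y$ with finite monodromy,
\item[iii)] integers $b,c\ge0$,
\end{enumerate}
such that for all $n\ge2$
$$
p^{c}\,\hat c_n(V)=p^bf_*\hat c_n(W),\qquad p^{c}\,c_n^{\sD}(E(V))=p^bf_*c_n^{\sD}(E(W)).
$$
\end{lem}

\begin{proof}
By \ref{prop:rigid} we may assume that $V$ is defined over $\sO_F[1/m]$, with determinant of finite order. Let $p$ be a prime not dividing $m$, and let $k$ be the residue field of a maximal ideal over $p$. Let $e$ be a power of $p$ which is at least the rank of $V$.

By Kawamata's covering lemma (\cite{EV}, 3.19), there is a finite surjective morphism $f:Y\to X$ from a smooth projective variety with the following properties: $D'=(f^*D)_{\rm red}$ has simple normal crossings, $f^*D=eD'$, and $\deg f$ divides a power of $e$. The monodromy of $f^*V\otimes k$ around a component of $D'$ has the form $(1+N)^e=1+N^e$ with $N$ nilpotent, so it is trivial. Thus $f^*V\otimes k$ extends to $Y$.

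After enlarging $F$, we can apply \ref{thm:one} and \ref{lem:whitney} on $(Y,D')$. We find $W$ and $b$ with
$$
p^bf^*\hat c_n(V)=p^b\hat c_n(W),\qquad p^bf^*c_n^{\sD}(E(V))=p^bc_n^{\sD}(E(W)).
$$
Apply $f_*$ and put $p^c=p^b\deg f$.
\end{proof}

\begin{thm} \label{thm:coniveau}
Let $V$ be a $\C$-local system on $(X,D)$ and let $n\ge2$. Then $\hat c_n(V)\in M^n(X)$. Consequently
$$
\hat c_n(V)\in N^{n-1}H^{2n-1}(X,\C/\Z(n)),
$$
and every point of $X$ has a Zariski neighborhood on which $\hat c_n(V)$ vanishes.
\end{thm}

\begin{proof}
If $D$ is empty, the first assertion follows from \ref{thm:finite} and \ref{prop:finite}. If $X$ is projective, \ref{lem:cover} and \ref{prop:finite} show that the class of $\hat c_n(V)$ modulo $M^n(X)$ is killed by powers of two different primes. So it is zero.

An element of $CH^n(X,1;\Q/\Z)$ is represented by a cycle of codimension $n$ on $X\times{\mathbb A}^1$. It restricts to zero outside the closure of the projection of this cycle to $X$, which has codimension $\ge n-1$. This gives the coniveau. As $n\ge2$, the cycle class in $H^{2n-1}(X,\Q(n)/\Z(n))$ vanishes at the generic point. By the theorem of Bloch and Ogus \cite{BO}, a section of $\sH^{2n-1}(\Q(n)/\Z(n))$ which vanishes at the generic point is zero. This gives the last assertion.
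\end{proof}

\begin{ex} \label{ex:G2}
Let $\lambda$ be a generator of $H^4(BG_2,\Z)$. Let $x,y,z$ be the generators of the cohomology modulo $2$ of the subgroup $(\Z/2)^3\subset G_2$. The restriction of $\lambda$ to this subgroup reduces modulo $2$ to the Dickson invariant of degree $4$, which is $Sq^1u$ for
$$
u=xyz+x^3+y^3+z^3+x^2y+x^2z+y^2z .
$$
The integral cohomology of $(\Z/2)^3$ in positive degrees injects into its cohomology modulo $2$. So the secondary class attached to $\lambda$ restricts to $u/2\in H^3((\Z/2)^3,\C/\Z)$.

Now take $X=\G_m^3$ and the monodromy $\Z^3\to(\Z/2)^3\subset G_2$. The squares of $x,y,z$ pull back to zero. Hence the secondary class has value $1/2$ on every torus $\{|t_i|=r_i\}$. Every nonempty Zariski open subset of $X$ contains such a torus. So this class is torsion, and it does not vanish at the generic point.
\end{ex}

\subsection{Comparison with the algebraic Chern-Simons classes}

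Let $(E,\nabla)$ be an algebraic bundle with a flat algebraic connection on $X$, and let $n\ge2$. The class $w_n(E,\nabla)\in H^0(X,\sH^{2n-1}(\C))$ of \cite{BE} is represented by $TP_n(A)$, where $A$ is the connection matrix in a local algebraic basis. The sheaf $\sH^{2n-1}(\Z(n))$ is torsion free (\cite{CV}, Th\'eor\`eme 3.1), so it is a subsheaf of $\sH^{2n-1}(\C)$.

\begin{thm} \label{thm:integral}
For every flat algebraic connection, regular at infinity or not, and all $n\ge2$, one has
$$
w_n(E,\nabla)\in H^0(X,\sH^{2n-1}(\Z(n))).
$$
In particular, let $A$ be any square matrix of rational $1$-forms on $X$ with $dA+A^2=0$. Then on some nonempty Zariski open subset of $X$, all periods of
$$
\frac{1}{(2\pi i)^n}\,\frac{(n-1)!^2}{(2n-1)!}\Tr A^{2n-1}
$$
are integers.
\end{thm}

\begin{proof}
Let $V$ be the local system of flat holomorphic sections of $E$. By \ref{thm:coniveau}, every point has a Zariski neighborhood on which $E$ is trivial and $\hat c_n(V)=0$. By \ref{sec:not}, 5b), the class of $TP_n(A)$ on this neighborhood maps to zero in $H^{2n-1}(\C/\Z(n))$. So it comes from $H^{2n-1}(\Z(n))$.
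\end{proof}

\subsection{Comparison with the Chern classes in the Chow groups}

\begin{thm} \label{thm:cycles}
Let $X$ be projective, let $V$ be a $\C$-local system on $(X,D)$, and put $E=E(V)$.
\begin{enumerate}
\item[1)] For every $n\ge2$ there is a torsion element $z_n\in CH^n(X)$ whose class in $H^{2n}_{\sD}(X,\Z(n))$ is $c_n^{\sD}(E)$. If $D$ is empty, one can take $z_n=c_n(E(W))$, with $W$ as in \ref{thm:finite}.
\item[2)] The element $z_2$ is unique. If $c_2(E)$ is torsion in $CH^2(X)$, then $c_2(E)=z_2$. If $c_2(E)$ is torsion modulo algebraic equivalence, then it is algebraically equivalent to $z_2$.
\end{enumerate}
\end{thm}

\begin{proof}
1) A bundle which is trivialized by a finite \'etale cover has torsion Chern classes in the Chow groups. So the case $D=\emptyset$ follows from \ref{thm:finite}. In general, \ref{lem:cover} shows that $c_n^{\sD}(E)$ is killed by powers of two different primes modulo the classes of torsion cycles.

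2) We use two facts on cycles of codimension $2$ (\cite{MS}, \cite{Mu}). First, the Deligne cycle map is injective on the torsion subgroup of $CH^2(X)$. This gives the first two assertions. Second, the group $A^2$ of algebraically trivial classes is divisible, and every torsion point of its Abel-Jacobi image comes from a torsion element of $A^2$.

Put $\xi=c_2(E)-z_2$, which has Deligne class zero, and assume $N\xi\in A^2$ with $N\ge1$. Choose $\alpha\in A^2$ with $N\alpha=N\xi$. The Deligne class of $\alpha$ is torsion, so it is the class of a torsion element $\alpha'\in A^2$. Then $\xi-\alpha+\alpha'$ is torsion and has Deligne class zero. Hence $\xi=\alpha-\alpha'\in A^2$.
\end{proof}

For a flat bundle on a projective variety, $w_2(E,\nabla)$ vanishes if and only if $c_2(E)$ is torsion modulo algebraic equivalence (\cite{BE}, 0.4). By \ref{thm:cycles}, the question of Bloch and Esnault for $n=2$ therefore has an integral form. It asks whether $c_2(E)$ is algebraically equivalent to the second Chern class of the bundle with finite monodromy constructed in \ref{thm:finite}.

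\section{Positive characteristic} \label{sec:p}

\subsection{Vanishing of the algebraic Chern-Simons classes}

The form $TP_n(A)$ makes sense in characteristic $p>2n-1$, where it is a unit multiple of $\omega(A)=\Tr A^{2n-1}$. The proof below uses the standard local splitting of the ring of differential operators over its center.

\begin{thm} \label{thm:charp}
Let $n\ge2$, and let $X$ be a smooth variety over a perfect field $k$ of characteristic $p>2n-1$. Then $w_n(E,\nabla)=0$ for every flat connection on $X$. That is, $\omega(A)$ is Zariski locally exact for every local connection matrix $A$.
\end{thm}

\begin{proof}
A closed form is locally exact if and only if the Cartier operator kills it. This can be checked after extending $k$ and completing at a closed point. So it suffices to show that $\omega(A)$ is exact over $S=k[[x_1,\ldots,x_d]]$.

We first check that $\omega(A)$ does not depend on the basis, modulo exact forms. Let $A$ and $B$ be two flat connection matrices, and let $\Theta$ be the curvature of $d+sA+tB$ over the triangle $s,t\ge0$, $s+t\le1$. Stokes' formula for $\Tr\Theta^n$ shows that
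$$
\omega(A-B)-\omega(A)+\omega(B)
$$
is exact. This is an algebraic identity which involves only denominators prime to $p$. A change of basis $g$ replaces $\omega(A)$ by $\omega(A-B)$, with $B=-dg\,g^{-1}$. If $g$ is diagonal or elementary, then $B^2=0$ and $\omega(B)=0$. Such matrices generate $GL_r(S)$.

Next we choose a good basis. The operators $\nabla_i=\nabla(\partial/\partial x_i)$ commute, and the $\psi_i=\nabla_i^p$ are $S$-linear. Put $S'=k[[x_1^p,\ldots,x_d^p]]$. The algebra $S'[\psi_1,\ldots,\psi_d]$ is commutative and finite over $S'$, hence complete. Its elements commute with all $\nabla_j$. By iteration we find in it elements $\theta_i$ with
$$
\theta_i=\psi_i+x_i^{p(p-1)}\theta_i^p .
$$
The operators $\nabla_i'=\nabla_i+x_i^{p-1}\theta_i$ commute with each other, and Jacobson's formula gives
$$
(\nabla_i')^p=\psi_i+x_i^{p(p-1)}\theta_i^p+(p-1)!\,\theta_i=0 .
$$
By Cartier descent there is a basis which is horizontal for $\nabla'$. In this basis the matrix of $\nabla$ is $A=-\sum_i x_i^{p-1}\theta_i\,dx_i$. The $\theta_i$ commute, so $A^2=0$ and $\omega(A)=0$.
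\end{proof}

Thus, for a flat connection in characteristic $0$, the class $w_n$ vanishes modulo almost all primes. Bloch and Esnault point out that, under a conjecture of Ogus, such a class is zero, and they apply this to Gau\ss-Manin systems (\cite{BE}, 0.6). By \ref{thm:charp}, that conjecture implies $w_n=0$ for all flat connections.

\end{document}
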